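\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}
\newenvironment{pf}{\noindent{\bf Proof.}}{\hfill $\square$\medskip}

\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\cG{{\mathcal G}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cV{{\mathcal V}}
\def\cY{{\mathcal Y}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fp{{\mathfrak p}}
\def\sM{{\sf M}}
\def\sfw{{\sf w}}
\def\ch{\operatorname{ch}}
\def\coh{\operatorname{coh}}
\def\Ext{\operatorname{Ext}}
\def\ext{\operatorname{ext}}
\def\Hom{\operatorname{Hom}}
\def\GKdim{\operatorname{GKdim}}
\def\Projnc{\operatorname{Proj}_{nc}}
\def\Fract{\operatorname{Fract}_{gr}}
\def\rad{\operatorname{rad}}
\def\rank{\operatorname{rank}}
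\def\Kalg{K_{\rm alg}}

\begin{document}

\title[Points on non-commutative surfaces]{Points and commutative curves on\\ non-commutative projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Non-commutative surfaces, point modules, Calabi-Yau algebras, Hilbert schemes, degeneracy loci.}
\subjclass{14A22, 16E65, 16P90, 16S38, 16W50}

\begin{abstract}
Let $k$ be an algebraically closed field, $A$ a prime, strongly noetherian, locally finite graded $k$-algebra of
GK-dimension 3, and $X=\Projnc(A)$. Suppose $X$ is smooth, in the sense that it satisfies Serre vanishing, Serre duality,
and the N\'eron-Severi theorem, and that its canonical class has non-zero degree. We prove that $X$ has infinitely many
points of the same multiplicity, and that either $A$ is birationally PI or $X$ contains a commutative curve.
No presentation of $A$ is used, so the result applies to twisted 3-Calabi-Yau algebras on arbitrary quivers.
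The points come from the locus where a matrix on a Hilbert scheme of curves drops rank.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Artin has conjectured a birational classification of non-commutative projective surfaces \cite{Ar}; see also \cite{SV}.
Each division ring on his list is either finite over its center or the function ring of a surface that contains a
commutative curve. Most of what is known about these surfaces is obtained from the points on that curve. Yet it is
not known whether a general non-commutative surface contains such a curve, or even a single point. We prove that the points and
the curve exist on every smooth surface whose canonical class has non-zero degree, with the expected exception,
in the case of the curve, of the birationally PI surfaces.

\subsection{}
\label{ssect.standing}
We fix an algebraically closed field $k$, of any characteristic, and a graded $k$-algebra $A=A_0\oplus A_1\oplus\cdots$
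with finite dimensional components. We always assume that $A$ is prime, that $\GKdim(A)=3$, and that $A$ is
{\sf strongly noetherian}, i.e., $A\otimes R$ is right noetherian for every commutative noetherian $k$-algebra $R$.
Modules are graded right modules.

We write $X=\Projnc(A)$. Thus $\coh X$ is the category of finitely generated $A$-modules modulo the finite dimensional ones,
$\pi M$ is the image of $M$ in it, $\cO=\pi A$, and $H^i(F)=\Ext^i(\cO,F)$.

\subsection{Smooth surfaces}
A {\sf family} over an irreducible variety $T$ is a locally finitely generated graded $\cO_T\otimes A$-module $\cY$ whose
components $\cY_j$ are vector bundles. Its fiber at a closed point $s$ is an $A$-module, and $Y_s$ denotes the image of that
fiber in $\coh X$. Let $\Kalg(X)$ be the quotient of $K_0(\coh X)\otimes\QQ$ by the span of all differences $[Y_s]-[Y_{s'}]$.

We call $X$ a {\sf smooth surface} if the following conditions hold.
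\begin{enumerate}
\item[(S1)]
If $M$ is finitely generated, then each $H^i(\pi M)$ is finite dimensional and, for $j\gg 0$, the map
$M_j\to H^0(\pi M(j))$ is bijective and $H^i(\pi M(j))=0$ for all $i>0$.
\item[(S2)]
There is an autoequivalence $\omega$ of $\coh X$ and there are natural isomorphisms
$\Ext^i(F,G)\cong\Ext^{2-i}(G,\omega F)^*$ for all $i\in\ZZ$.
\item[(S3)]
$\dim_\QQ \Kalg(X)<\infty$.
\end{enumerate}
For a commutative smooth projective surface these are Serre vanishing, Serre duality, and the N\'eron-Severi theorem.
Condition (S1) follows from the Artin-Zhang condition $\chi$ \cite[\S\S3,7]{AZ1}.

\subsubsection{Points and curves}
The function $n\mapsto\sum_i(-1)^i\dim H^i(F(n))$ is a quasi-polynomial (Lemma \ref{lem.quasi}). The {\sf Hilbert polynomial}
$P_F$ is the average of the polynomials that give this function on the various residue classes, and $\dim F:=\deg P_F$.
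A {\sf point} is a simple object of dimension 0, so fat points are allowed. A {\sf curve} is an object of dimension 1.
Points are always counted up to isomorphism.

\subsubsection{The canonical degree}
We say that $X$ has {\sf canonical degree zero} if $P_{\omega^j\cO}-P_\cO$ is constant for some $j\ge 1$.
For a commutative surface with canonical class $K$ and hyperplane class $H$ this says that $K\cdot H=0$.

\subsection{The main results}

\begin{thm}
\label{thm.points}
A smooth surface of non-zero canonical degree has infinitely many points with the same Hilbert polynomial.
\end{thm}

We say $A$ is {\sf birationally PI} if the degree-zero part of its graded ring of fractions, $\Fract(A)$, satisfies a polynomial
identity. For a domain this means that the function ring of $X$ is finite over its center.

\begin{thm}
\label{thm.curve}
If $X$ is a smooth surface of non-zero canonical degree, then either $A$ is birationally PI or $A$ has a graded prime
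ideal $\fp$ such that $\GKdim(A/\fp)=2$.
\end{thm}

Artin and Stafford describe noetherian prime graded algebras of GK-dimension 2 in terms of orders over commutative curves
\cite{AS1,AS2}. It is in that sense that $\fp$ defines a commutative curve on $X$.

Both theorems rest on the next one. It shows that a curve with no point on it must have canonical degree zero.

\begin{thm}
\label{thm.simple}
If $S$ is a simple object of dimension 1 on a smooth surface, then $P_{\omega S}=P_S$.
\end{thm}

\subsection{The method of proof}
Let $J(\sfw)$ be the Jacobian algebra of a cubic superpotential in three variables. Building on \cite{ATV}, Mori and Smith
\cite{MS} decide whether $J(\sfw)$ is 3-Calabi-Yau, and find its point scheme, from the rank of a $3\times 3$ matrix $\sM$
of linear forms on $\PP^2$. There, points exist because $\det\sM$ has to vanish somewhere.

On a general surface we have no such $\PP^2$, and no way to predict the Hilbert function of a point. But there are always curves,
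for example $\pi(A/aA)$ with $a$ regular, and our argument, which also turns on the rank of a matrix, starts from them.

\subsubsection{An example}
Let $A=J(\sfw)$ be 3-Calabi-Yau and let $M=A/aA$ with $0\ne a\in A_1$. For $0 \ne b\in A_1$, the space $\Hom_A(A/bA,M(t))$ is the kernel of
right multiplication by $b$ from $M_t$ to $M_{t+1}$. This is a $(t+2)\times(t+1)$ matrix $\sM_t$ of linear forms in $b$,
and the expected number of points in $\PP(A_1)$ where it drops rank is $\binom{t+2}{2}$. For $t=0$ the only such point is $b=a$.
For $t>0$ each such point gives a map $A/bA\to M(t)$ whose cokernel has GK-dimension 1, and hence a point of $X$.

\subsubsection{The general case}
We replace $\PP(A_1)$ by a complete family of deformations of a simple curve $S$, and $\binom{t+2}{2}$ by a Chern number $u(t)$.
We cannot compute $u(t)$, but it satisfies a linear recurrence, and $u(0)\ne 0$ because $S$ belongs to its own family.
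Hence the rank drops for some $t>0$, and this contradicts the simplicity of $S$. The details are in \S\S\ref{sect.hilb}--\ref{sect.simple}.
In \S\ref{sect.few} we use growth estimates to show that the points obtained in this way cannot all be isolated.

\subsection{Some consequences}

\subsubsection{}
\label{ssect.CY}
The algebra $A$ is {\sf twisted Calabi-Yau of dimension 3} if it has a finite resolution by finitely generated projective
$A^e$-modules, $\Ext^i_{A^e}(A,A^e)=0$ for $i\ne 3$, and $\Ext^3_{A^e}(A,A^e)\cong{}_\nu A_1(\ell)$ for a graded automorphism
$\nu$ and an integer $\ell$. The next result places no restriction on the quiver of $A$ or on the degree of its superpotential.

\begin{cor}
\label{cor.CY}
Let $A$ be as in \S\ref{ssect.standing}. If $A_0$ is semisimple and $A$ is twisted Calabi-Yau of dimension 3, then the conclusions of
Theorems \ref{thm.points} and \ref{thm.curve} hold. Moreover, every finitely generated $A$-module of GK-dimension 2 has a quotient of
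GK-dimension 1.
\end{cor}

\subsubsection{}
The algebra $A$ is {\sf projectively simple} \cite{RRZ} if its non-zero graded ideals have finite codimension. By Theorem \ref{thm.curve},
if $A$ is projectively simple and $X$ is smooth of non-zero canonical degree, then $A$ is birationally PI.

\subsection{Earlier work}
The existence theorems for points that we know of start from particular generators and relations. This is so for the regular algebras of
dimension 3 \cite{ATV,St,MS}, for quantum planes \cite{BP}, and for the algebras attached to del Pezzo quivers \cite{AOU,OU}. Point modules over
non-connected algebras are studied in \cite{La}. In the birational geometry of Van den Bergh \cite{VdB} and Rains \cite{Ra} the commutative
curve is assumed or is built into the construction.

Our main tool is the Hilbert scheme of Artin and Zhang \cite{AZ2}. Chan and Nyman \cite{CN} used it to deform curves on surfaces satisfying
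hypotheses similar to ours. The reason that $u(0)\ne0$ is the one used by Ellingsrud and Str{\o}mme \cite{ES} and Beauville \cite{Be} to
express the diagonal of a moduli space of sheaves as a Chern class. The estimates in \S\ref{sect.few} are of Golod-Shafarevich type.
The passage from points to a factor ring in \S\ref{sect.curve} is in the spirit of \cite{ATV} and \cite{RZ}.

\subsection{What is not proved}
We do not prove Artin's conjecture. We also leave open the existence of points on surfaces of canonical degree zero, and on those that fail
to be smooth or strongly noetherian.

\section{Preliminaries}

In \S\S2--\ref{sect.few}, $X$ is a smooth surface.

\subsection{Notation}
\label{ssect.notation}
We write $\hom$ and $\ext^i$ for the dimensions of $\Hom$ and $\Ext^i$ in $\coh X$, and $\Hom_A$ and $\Ext^i_A$ for the groups in the category
of graded modules with degree-preserving maps. By (S2), $\Ext^i(F,G)=0$ for $i>2$, and $\omega(F(1))\cong(\omega F)(1)$.

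The module $\Gamma(F):=\bigoplus_{j\in\ZZ}H^0(F(j))$ has no non-zero finite dimensional submodule, and
$\Hom(\pi M,F)=\Hom_A(M,\Gamma(F))$.

An object $F$ is {\sf $n$-regular} if $H^i(F(j))=0$ for all $i>0$ and $j\ge n$. A module $M$ is {\sf $n$-regular} if $\pi M$ is and
$M_j=H^0(\pi M(j))$ for all $j\ge n$. Positive shifts preserve $n$-regularity.

Let $F$ be $n$-regular and let $P_\bullet\to M$ be a resolution by finite sums of modules $A(-j)$ with $j\ge n$. Then
\begin{equation}
\label{eq.compute}
\Ext^i(\pi M,F)\;\cong\;H^i\big(\Hom_A(P_\bullet,\Gamma(F))\big).
\end{equation}
Since $\pi M=\pi(M_{\ge n})$, all Ext groups in $\coh X$ are finite dimensional. In particular, a simple object has endomorphism ring $k$. Define
$$
\chi(E,F):=\hom(E,F)-\ext^1(E,F)+\ext^2(E,F).
$$
By (S2), $\chi(E,F)=\chi(F,\omega E)$.

\subsection{Families}

\begin{lem}
\label{lem.family}
Let $\cY$ be a family over $T$.
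\begin{enumerate}
\item
For each $n$ there is a resolution $\cP_\bullet\to\cY_{\ge n}$ in which $\cP_i$ is a finite sum
$\bigoplus_{j\ge n}\cV_{ij}\otimes A(-j)$ and the $\cV_{ij}$ are vector bundles. It restricts to a resolution of every fiber.
\item
There is an $n$ such that all fibers of $\cY$ are $n$-regular.
\end{enumerate}
\end{lem}
\begin{pf}
(1)
The ring $\cO_T(U)\otimes A$ is right noetherian for affine $U$. Hence finitely many $\cY_j$ generate $\cY_{\ge n}$, and the kernel of the
resulting map $\bigoplus\cY_j\otimes A(-j)\to\cY_{\ge n}$ is again a family. Now repeat. In each degree the sequences are locally split.

(2)
Take such a resolution, and $n$ so large that the fibers of $\cP_0,\ldots,\cP_3$ are $n$-regular. Because $H^3=0$, the images in $\coh X$ of a
fiber of $\cY$ and of its first two syzygies are $n$-regular. For $j\ge n$ the functor $H^0(-(j))$ therefore preserves the exactness of the
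presentation of $Y_s$ given by $\cP_1\to\cP_0$. The result follows.
\end{pf}

\begin{lem}
\label{lem.complex}
Let $\cY$ be a family over $Q$, and fix a resolution $\cP_\bullet\to\cY_{\ge n}$ as in Lemma \ref{lem.family}.
To each family $\cG$ over $T$ with $n$-regular fibers one can attach a complex of vector bundles
$$
K^0\longrightarrow K^1\longrightarrow K^2
$$
on $Q\times T$ whose fiber at $(q,s)$ has cohomology $\Ext^*(Y_q,G_s)$. Its restriction to $Q\times\{s\}$ depends only on $G_s$, and a short
exact sequence of $n$-regular objects gives a short exact sequence of complexes on $Q$.
\end{lem}
\begin{pf}
Applying $\Hom(-,\cG)$ to $\cP_\bullet$ gives a complex $(L^\bullet,d)$ of vector bundles
$L^i=\bigoplus_j\cV_{ij}^*\boxtimes\cG_j$. By (\ref{eq.compute}) its fibers compute $\Ext^*(Y_q,G_s)$, so they are exact in degrees $\ge3$.
The ranks of $d^2$ and $d^3$ are lower semicontinuous and have constant sum, so are constant. Hence $\ker d^2$ is a subbundle whose
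formation commutes with taking fibers. Take $K^0=L^0$, $K^1=L^1$, and $K^2=\ker d^2$. The last assertion is clear for $L^\bullet$, and
it passes to $K^\bullet$ because $L^\bullet$ is exact in degree 3.
\end{pf}

Taking $Q$ to be a point, we see that $\chi(E,G_s)$ does not depend on $s$. Neither does $\chi(G_s,E)=\chi(\omega^{-1}E,G_s)$.
Thus $\chi$ is a bilinear form on $\Kalg(X)$.

\subsection{Hilbert polynomials}

\begin{lem}
\label{lem.quasi}
There is an $N\ge1$ such that, for all $E$ and $F$, the function $n\mapsto\chi(E,F(n))$ is a polynomial on each coset of $N\ZZ$ in $\ZZ$.
These polynomials have degree at most $\dim F$.
\end{lem}
\begin{pf}
The shift is an automorphism of $\Kalg(X)$. By (S3), $f(n):=\chi(E,F(n))$ satisfies, on all of $\ZZ$, a linear recurrence whose first and last
coefficients are non-zero. Let $F=\pi M$. By (\ref{eq.compute}) there is a $c$ such that $|f(n)|\le c\sum_{|j|\le c}\dim M_{n+j}$ for $n\gg0$.
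Hence $\sum_{n\ge0}f(n)z^n$ is a rational function with integer coefficients of polynomial growth. By Fatou's lemma and Kronecker's theorem its
poles are roots of unity. So $f$ agrees with a quasi-polynomial for $n\gg0$ and, by the recurrence, for all $n$. Finitely many objects span
$\Kalg(X)$, so one period $N$ serves for all $E$ and $F$.

For $n\gg0$ we have $\chi(\cO,F(n))=\dim M_n\ge0$. The leading terms of its constituent polynomials therefore do not cancel in $P_F$, whence
$\dim M_n=O(n^{\dim F})$. The bound on $|f(n)|$ now gives the last assertion.
\end{pf}

We fix this $N$, and write $P\le P'$ if $P(x)\le P'(x)$ for $x\gg0$. The following facts will be used without comment.
\begin{itemize}
\item
$P_F$ is additive, $P_F>0$ if $F\ne0$, $P_{F(1)}(x)=P_F(x+1)$, and $\GKdim(M)=1+\dim\pi M$ if $\pi M\ne0$. In particular, $\dim\cO=2$.
\item
Since $\chi(\cO,\omega^{\pm1}F(n))=\chi(\omega^{\mp1}\cO,F(n))$, the functor $\omega$ preserves dimension, and $P_{\omega F}$ depends only on the class
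of $F$ in $\Kalg(X)$.
\item
If $\dim F=0$, then $P_F\in\frac1N\ZZ$, so $F$ has length at most $NP_F$. If $\dim F=1$, the leading coefficient of $P_F$ is in $\frac{1}{N^2}\ZZ$,
so a chain of subobjects of $F$ has only finitely many factors of dimension 1.
\item
If $S$ is simple and there is a non-zero map $S\to F$ or $F\to S$, then $P_S\le P_F$. If equality holds, the map is an isomorphism.
\end{itemize}

\subsection{The graded ring of fractions}
\label{ssect.fract}
Let $\cR$ be the set of homogeneous regular elements of $A$. Because $A$ is prime and right noetherian, $\cR$ is a right Ore set, it meets every non-zero graded
two-sided ideal, and $\Fract(A)=A\cR^{-1}$ has no proper non-zero graded ideal \cite{GS}. In particular, $\cR$ has elements of positive degree.

If $a\in A_m$, $m>0$, has zero right annihilator, then $\pi(A/aA)$ is a curve with Hilbert polynomial $P_\cO(x)-P_\cO(x-m)$.

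\section{Deformations of a simple object}
\label{sect.hilb}

\subsection{}
The next result is the reason for assuming that $A$ is strongly noetherian.

\begin{thm}
\cite[Thm.~E4.3]{AZ2}
\label{thm.AZ}
Let $M$ be a finitely generated module over a strongly noetherian connected graded algebra, and let $h:\ZZ\to\ZZ$.
The functor of flat families of graded quotients of $M$ with Hilbert function $h$ is represented by a projective scheme.
\end{thm}

This also holds for our $A$, which need not be connected. To see this, let $A'=k+A_{\ge1}$, let $R$ be commutative noetherian, and put $J=A_{\ge1}\otimes R$.
If $I$ is a right ideal of $A'\otimes R$, then $IJ$ is finitely generated over $A\otimes R$, hence over $A'\otimes R$, and $I/IJ$ lies in the finite $R$-module
$I(A\otimes R)/IJ$. So $A'$ is strongly noetherian. The $A$-module quotients of $M$ form a closed subscheme of the scheme of $A'$-module quotients.

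\subsection{}
We now produce the variety that will play the role of $\PP^2$.

\begin{prop}
\label{prop.Q}
Let $S$ be a simple object in $\coh X$. There is a family $\cY$ over an irreducible projective variety $Q$ such that
$$
Z\;:=\;\{q\in Q\;|\;Y_q\cong S\}
$$
is non-empty, closed, and of codimension at least $1-\chi(S,S)$.
\end{prop}
\begin{pf}
Choose $m$ such that $S$ is $m$-regular and $V:=H^0(S(m))\ne0$. Let $M=\Gamma(S)_{\ge m}$. Each non-zero $v\in V$ gives a map
$\phi_v:A(-m)\to M$. Its cokernel is finite dimensional because $S$ is simple. For large $n$, surjectivity of $\phi_v$ in all degrees $\ge n$ can be
checked in finitely many degrees, so is an open condition on $v$. Hence there is an $n\ge m$ such that {\it every} $\phi_v$, $v \ne 0$, is surjective in degrees $\ge n$.

Let $H$ be the projective scheme of quotients of $A(-m)_{\ge n}$ having the Hilbert function of $M_{\ge n}$. The submodules
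$I_v:=(\ker\phi_v)_{\ge n}$ define a morphism $\iota:\PP(V)\to H$, where $\PP(V)$ is the space of lines in $V$.

Suppose a submodule $I$ defines a point of $H$ and the corresponding quotient is isomorphic to $S$ in $\coh X$. The resulting map $\cO(-m)\to S$ is a
non-zero $v\in V$. Since $\phi_v(I)$ is a finite dimensional submodule of $M$, it is zero. Thus $I\subseteq I_v$, and $I=I_v$ because they have the same Hilbert
function. The locus in $H$ where the quotient is isomorphic to $S$ is therefore $\iota(\PP(V))$. It is closed and has dimension at most $\dim V-1$.

Fix $v \ne 0$. The tangent space to $H$ at $\iota(v)$ is $\Hom_A(I_v,M_{\ge n})$, and the obstructions to lifting a flat quotient lie in $\Ext^1_A(I_v,M_{\ge n})$.
As for any Quot scheme (the proof of \cite[Prop.~2.2.8]{HL} applies without change), the dimension of $H$ at $\iota(v)$ is at least the difference of their
dimensions. Since $I_v$ lives in degrees $\ge n$, (\ref{eq.compute}) identifies these spaces with $\Hom(\pi I_v,S)$ and $\Ext^1(\pi I_v,S)$. The sequence
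$0\to\pi I_v\to\cO(-m)\to S\to0$ shows that $\Ext^2(\pi I_v,S)=0$. Hence
$$
\dim_{\iota(v)}H\;\ge\;\chi(\pi I_v,S)\;=\;\dim V-\chi(S,S).
$$
Let $Q$ be a component of $H$ through $\iota(v)$ of largest dimension, with its reduced structure, and let $\cY$ be the restriction of the universal quotient.
\end{pf}

\section{When is a curve simple?}
\label{sect.simple}

\subsection{}
This section proves Theorem \ref{thm.simple}. We need the following case of the Thom-Porteous formula.

\begin{thm}
\cite[Thm.~14.4]{Fu}
\label{thm.porteous}
Let $\sM:E\to E'$ be a map of vector bundles on an irreducible variety $Q$, where $e:=\rank E'-\rank E\ge0$. Let $Z$ be the locus where $\sM$ is not injective on fibers.
Every component of $Z$ has codimension at most $e+1$. If they all have codimension $e+1$, then $c_{e+1}(E'-E)\cap[Q]$ is the class of a positive cycle with support $Z$.
\end{thm}

\subsection{The set-up}
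Let $S$ be a simple curve and suppose, contrary to Theorem \ref{thm.simple}, that $P_{\omega S}\ne P_S$.
Let $G$ be whichever of $S$ and $\omega S$ has the larger Hilbert polynomial. Put $e:=-\chi(S,S)$, and let $Q$, $\cY$, and $Z$ be as in Proposition \ref{prop.Q}.
Every $Y_q$ has the same class as $S$ in $\Kalg(X)$.

\begin{lem}
\label{lem.rank}
We have $e\ge0$, and $\chi(Y_q,G(Nt))=-e$ for all $q\in Q$ and $t\in\ZZ$.
\end{lem}
\begin{pf}
The simple objects $S(Nt)$ have distinct Hilbert polynomials. So, for all but at most two values of $t$, both $\Hom(S,S(Nt))$ and
$\Ext^2(S,S(Nt))\cong\Hom(S(Nt),\omega S)^*$ are zero. For those $t$, $f(t):=\chi(S,S(Nt))\le0$. By Lemma \ref{lem.quasi}, $f$ is a polynomial of degree $\le1$.
It is therefore a constant $\le 0$, and that constant is $f(0)=-e$. Finally, $\chi(S,\omega S(Nt))=\chi(S(Nt),S)=f(-t)$.
\end{pf}

\begin{lem}
\label{lem.table}
For $q\in Q$ and $t\ge0$, Table \ref{table} is correct.
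\end{lem}

\begin{table}[ht]
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l||l|l|}
\hline
 & $P_{\omega S}<P_S$, \; $G=S$ & $P_{\omega S}>P_S$, \; $G=\omega S$ \\
\hline\hline
$\Hom(Y_q,G(t))\ne0$ & $\Longleftrightarrow$ $t=0$ and $q\in Z$ & never \\
\hline
$\Ext^2(Y_q,G(t))\ne0$ & never & $\Longleftrightarrow$ $t=0$ and $q\in Z$ \\
\hline
\end{tabular}
\end{center}
\vskip .1in
\caption{Where does the rank drop?}
\label{table}
\end{table}

\begin{pf}
The object $G(t)$ is simple, and $P_{G(t)}\ge P_G$ with equality only when $t=0$.

If there is a non-zero map $Y_q\to G(t)$, then $P_{G(t)}\le P_{Y_q}=P_S$. This forces $G=S$, $t=0$, and $Y_q\cong S$.
If $\Ext^2(Y_q,G(t))\ne0$, there is a non-zero map $G(t)\to\omega Y_q$, so $P_{G(t)}\le P_{\omega Y_q}=P_{\omega S}$. This forces $G=\omega S$, $t=0$, and
$\omega Y_q\cong\omega S$. The converses are clear.
\end{pf}

\subsection{The number $u(t)$}
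The shift by $N$ is an automorphism of $\Kalg(X)$, so there are integers $a_0,\ldots,a_r$ with $a_0a_r\ne0$ such that
\begin{equation}
\label{eq.relation}
a_0[G]+a_1[G(N)]+\cdots+a_r[G(Nr)]\;=\;0\qquad\hbox{in }\Kalg(X).
\end{equation}
This equality is a consequence of finitely many short exact sequences and finitely many families. By Lemma \ref{lem.family}(2), there is an $n$ such that $G$, the terms of those sequences, and the
fibers of those families are all $n$-regular. So are their positive shifts.

Fix a resolution of $\cY_{\ge n}$. For an $n$-regular object $F$, let $K^\bullet(F)$ be the complex on $Q$ given by Lemma \ref{lem.complex}, and let
$$
\Phi(F)\;:=\;[K^1(F)]-[K^0(F)]-[K^2(F)]
$$
in the Grothendieck group of vector bundles on $Q$. Let $\eta$ be an ample divisor class on $Q$ and $d=\dim Q$. By Proposition \ref{prop.Q}, $d\ge e+1$. For $t\ge0$ define
$$
u(t)\;:=\;\deg\Big(c_{e+1}\big(\Phi(G(Nt))\big)\,\eta^{d-e-1}\cap[Q]\Big).
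$$

\begin{prop}
\label{prop.u}
With the above notation,
\begin{enumerate}
\item
$u(t)=0$ for all $t>0$;
\item
$u(0)\ne0$;
\item
there are non-zero complex numbers $\lambda_i$ and polynomials $g_i$ such that $u(t)=\sum_ig_i(t)\lambda_i^t$ for all $t\ge0$.
\end{enumerate}
\end{prop}
\begin{pf}
(1)
By Lemma \ref{lem.table}, in $K^\bullet(G(Nt))$ the first map is injective and the second is surjective on every fiber. Hence $\Phi(G(Nt))$ is the class of a vector bundle.
By Lemma \ref{lem.rank} its rank is $e$, so its Chern class $c_{e+1}$ is zero.

(2)
Write $K^\bullet=K^\bullet(G)$. Suppose $G=S$. Then $K^1\to K^2$ is surjective; let $E'$ be its kernel. We have $\Phi(G)=[E']-[K^0]$, which has rank $e$, and the map $\sM:K^0\to E'$ fails to be
injective exactly on $Z$. By Proposition \ref{prop.Q}, $Z$ is non-empty and has codimension at least $e+1$. By Theorem \ref{thm.porteous},
$c_{e+1}(\Phi(G))\cap[Q]$ is the class of a non-zero positive cycle. Since $\eta$ is ample, $u(0)>0$.

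Suppose $G=\omega S$. Then $K^0$ is a subbundle of $K^1$, and the dual of the map $K^1/K^0\to K^2$ fails to be injective exactly on $Z$. The same argument applied to this dual map gives $(-1)^{e+1}u(0)>0$.

(3)
Let $R$ be the graded $\QQ$-algebra generated by the Chern classes of vector bundles on $Q$, modulo the elements $\alpha$ such that $\deg(\alpha\beta\cap[Q])=0$ for all $\beta$.
By Lemma \ref{lem.complex}, the Chern character $\ch\Phi(F)\in R$ is additive on short exact sequences of $n$-regular objects. It is also constant on families with $n$-regular fibers, because Chern numbers
are constant in a family of vector bundles on $Q$ over an irreducible base \cite[Ch.~10]{Fu}.

Shifting the sequences and families that prove (\ref{eq.relation}) by $Nt$, we obtain
$$
\sum_{i=0}^ra_i\,\ch\Phi\big(G(N(t+i))\big)\;=\;0\qquad\hbox{for all }t\ge0.
$$
Since $a_0a_r\ne0$, it follows that $\ch\Phi(G(Nt))$ is a finite sum of terms $t^j\lambda^t\alpha$ with $\lambda\ne0$ and $\alpha\in R\otimes{\mathbb C}$, and this expression is valid for all $t\ge0$.
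But $c_{e+1}$ is a universal polynomial in the components of $\ch$, so $u(t)$ has the stated form.
\end{pf}

\subsection{Proof of Theorem \ref{thm.simple}}
A function of the form in Proposition \ref{prop.u}(3) that vanishes for all $t>0$ is identically zero. So the three parts of that proposition contradict one another.
We conclude that $P_{\omega S}=P_S$. \hfill$\square$

\section{Surfaces with few points}
\label{sect.few}

\subsection{}
We say $X$ has {\sf few points} if only finitely many points have any given Hilbert polynomial. Since $P_p\in\frac1N\ZZ$ for a point $p$, in that case
only finitely many points have $P_p$ below any given bound. Theorem \ref{thm.points} says that a smooth surface with few points has canonical degree zero.
To prove it we show that such a surface has only finitely many points, and then that it has a curve $\pi(A/aA)$ of finite length.

\subsection{The radical filtration}
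A point $p$ is {\sf periodic} if $p(m)\cong p$ for some $m>0$. Let $\Sigma$ be a finite set of periodic points. For $F\in\coh X$, let $\rad F$ be the intersection of the kernels of all maps
$F\to p$ with $p\in\Sigma$. The canonical map
\begin{equation}
\label{eq.top}
F\;\longrightarrow\;\bigoplus_{p\in\Sigma}p\otimes\Hom(F,p)^*
\end{equation}
has kernel $\rad F$. It is surjective because its composition with any non-zero map from the right-hand side to a point is non-zero.
Let $\lambda_F(n)$ be the length of $F/\rad^nF$. Then
\begin{equation}
\label{eq.layer}
\lambda_F(n+1)-\lambda_F(n)\;=\;\sum_{p\in\Sigma}\hom(\rad^nF,p).
\end{equation}

\begin{lem}
\label{lem.growth}
For every non-zero $F$, $\lambda_F(n)=O(n^{\dim F})$.
\end{lem}
\begin{pf}
Let $\Sigma'$ be the finite set of all shifts of members of $\Sigma$, and $\fa$ the annihilator of $\bigoplus_{p\in\Sigma'}\Gamma(p)$. Since $\Sigma'$ is closed under shifts, $(A/\fa)_j$ embeds in
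$\bigoplus_{p\in\Sigma'}\Hom_k(H^0(p),H^0(p(j)))$. So there is a $b$ such that $\dim(A/\fa)_j\le b$ for all $j$.

Write $F=\pi M$. By induction, $\pi(M\fa^n)\subseteq\rad^nF$. Choose $c\ge1$ such that the module $M$, the right ideal $\fa$, and the algebra $A$ are all generated in degrees $\le c$.
For $i<n$, the $A/\fa$-module $L^i:=M\fa^i/M\fa^{i+1}$ is generated in degrees $\le cn$. Hence $L^i_{\ge cn}$ is generated by the $L^i_j$ with $cn\le j<cn+c$, and every component of
$L^i_{\ge cn}$ has dimension at most $b\sum_{j=cn}^{cn+c-1}\dim L^i_j$. Summing over $i<n$ gives
$$
\lambda_F(n)\;\le\;N P_{\pi(M/M\fa^n)}\;\le\;Nb\sum_{j=cn}^{cn+c-1}\dim M_j ,
$$
and the right-hand side is $O(n^{\dim F})$.
\end{pf}

\subsection{}
The next two results derive lower bounds for $\lambda_F$ from the Euler form.

\begin{prop}
\label{prop.finite}
If $X$ has few points, then it has only finitely many, and they are periodic.
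\end{prop}
\begin{pf}
A point has the same Hilbert polynomial as its shifts, so every point is periodic.

We first show that $\chi(p,p)>0$ for every point $p$. Apply Proposition \ref{prop.Q} to $p$. Each $Y_q$ has a simple quotient $p'$, and $p'$ belongs to the finite set of points with
$P_{p'}\le P_p$. By Lemma \ref{lem.complex} the sets $\{q\;|\;\Hom(Y_q,p')\ne0\}$ are closed. They cover the irreducible variety $Q$, so one of them is $Q$. Since it contains $Z$, the corresponding $p'$ is $p$.
Thus every $Y_q$ maps onto $p$ and so is isomorphic to $p$. Hence $Z=Q$, which gives $1-\chi(p,p)\le0$. Clearly $\chi(p,p)\le2$.

Suppose there are infinitely many points. Choose $p_1,p_2,\ldots$ so that $p_j$ is not isomorphic to $p_i$, $\omega p_i$, or $\omega^{-1}p_i$ when $i<j$.
Then $\chi(p_i,p_j)=-\ext^1(p_i,p_j)\le0$ for all $i\ne j$. By Ramsey's theorem we may pass to a subsequence and assume that one of the following holds:
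\begin{enumerate}
\item[(a)] $\chi(p_i,p_j)=0$ for all $i<j$;
\item[(b)] $\chi(p_j,p_i)=0$ for all $i<j$;
\item[(c)] $\chi(p_i,p_j)\le-1$ for all $i\ne j$.
\end{enumerate}
In cases (a) and (b) the matrix $(\chi(p_i,p_j))$ is triangular with non-zero diagonal. The classes $[p_i]$ are then linearly independent, contrary to (S3).

In case (c), let $\Sigma=\{p_1,p_2,p_3,p_4\}$. Then $\sum_{p\in\Sigma}\chi(p',p)\le-1$ for each $p'\in\Sigma$. Choose $m$ so that the members of $\Sigma$ are $m$-regular and $H^0(p_1(m))\ne0$.
Put $F=\cO(-m)$ and $F_n=\rad^nF$. For $p\in\Sigma$ the group $\Ext^2(F_n,p)$ is a quotient of $\Ext^2(F,p)=0$, so $\hom(F_n,p)\ge\chi(F_n,p)$. By (\ref{eq.layer}),
$$
\lambda_F(n+1)-\lambda_F(n)\;\ge\;\sum_{p\in\Sigma}\chi(F,p)-\sum_{p\in\Sigma}\chi(F/F_n,p)\;\ge\;1+\lambda_F(n).
$$
So $\lambda_F$ grows exponentially, contrary to Lemma \ref{lem.growth}.
\end{pf}

For the rest of \S\ref{sect.few} we assume that $X$ has few points, and $\Sigma$ denotes the finite set of all points. We fix $j\ge1$ such that $\omega^jp\cong p$ for all $p\in\Sigma$.
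We extend $\chi$ and $\omega$ linearly to formal real combinations $v=\sum_{p\in\Sigma}v_p\,p$.

\begin{lem}
\label{lem.v}
Suppose that all $v_p\ge0$, that $\omega v=v$, and that $\chi(p,v)\le0$ for all $p\in\Sigma$. Then $\chi(F,v)\le0$ whenever $\dim F\le1$.
\end{lem}
\begin{pf}
By hypothesis this holds when $\dim F=0$. Suppose $F$ is a curve with $\chi(F,v)>0$. Dividing $F$ by its largest subobject of dimension 0 does not decrease $\chi(F,v)$,
so we may assume that no point embeds in $F$.

Let $F_n=\rad^nF$ and $p\in\Sigma$. Then $\ext^2(F_n,p)=\hom(\omega^{-1}p,F_n)=0$. For $n\ge1$ we also have $\Hom(\omega^{-1}p,F_{n-1})=0$, so
$$
\ext^1(F_n,p)\;=\;\ext^1(\omega^{-1}p,F_n)\;\ge\;\hom(\omega^{-1}p,F_{n-1}/F_n)\;=\;\hom(F_{n-1},\omega^{-1}p).
$$
Let $\alpha_n=\sum_pv_p\hom(F_n,p)$. Since $\omega v=v$ and $\chi(F/F_n,v)\le0$,
$$
\alpha_n\;=\;\chi(F_n,v)+\sum_pv_p\ext^1(F_n,p)\;\ge\;\chi(F,v)+\alpha_{n-1}.
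$$
Thus $\alpha_n\ge n\,\chi(F,v)$. By (\ref{eq.layer}), $\lambda_F$ grows at least quadratically, contrary to Lemma \ref{lem.growth}.
\end{pf}

\subsection{A curve of finite length}

\begin{lem}
\label{lem.a}
There is an $m>0$ and an $a\in A_m$ with zero right annihilator such that the curve $C=\pi(A/aA)$ satisfies $\Hom(C,p)=0$ and $\chi(C,p)=0$ for all $p\in\Sigma$.
\end{lem}
\begin{pf}
By (S1) and the surjectivity of (\ref{eq.top}) for $F=\cO$, the map
$$
A_m\;\longrightarrow\;\bigoplus_{p\in\Sigma}\Hom_k\big(H^0(p),H^0(p(m))\big)
$$
is surjective for $m\gg0$. Take $m$ large and so divisible that $p(m)\cong p$ for all $p\in\Sigma$ and $A_m$ contains some $b\in\cR$.
Choose $a'\in A_m$ that maps $H^0(p)$ bijectively to $H^0(p(m))$ for every $p$. For all but finitely many $\lambda\in k$, $a'+\lambda b$ has the same property.

The right annihilators of the elements $a'+\lambda b$, $\lambda\in k$, lie in distinct eigenspaces for left multiplication by $b^{-1}a'$ on $\Fract(A)$. Their sum is therefore direct, and
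all but finitely many are zero because $A$ is right noetherian. Take $a=a'+\lambda b$ for a general $\lambda$, and apply $\Hom(-,p)$ to $0\to\cO(-m)\to\cO\to C\to0$.
\end{pf}

\begin{prop}
\label{prop.length}
The curve $C$ in Lemma \ref{lem.a} has finite length.
\end{prop}
\begin{pf}
Suppose not. Since $C$ is noetherian, it has an infinite descending chain of subobjects with simple factors. Only finitely many of those factors are curves.
Hence there is a subobject $C'$ such that $C/C'$ has finite length and $C'$ has 0-dimensional quotients of arbitrarily large length.

Each $C'/\rad^nC'$ has finite length, so those quotients have arbitrarily large Loewy length. An object of finite length embeds in a finite direct sum of its quotients with simple socle,
so one of these quotients has the same Loewy length as the object. Thus $C'$ has 0-dimensional quotients $E_1,E_2,\ldots$ with simple socles whose lengths tend to infinity. For $p\in\Sigma$,
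$$
\chi(E_n,p)\;\le\;\hom(E_n,p)+\hom(\omega^{-1}p,E_n)\;\le\;\hom(C',p)+1.
$$
Divide the formal sum of the composition factors of $E_n$ by the length of $E_n$, and let $\delta$ be the limit of a convergent subsequence.
Then $\delta$ is non-zero, has non-negative coefficients, and satisfies $\chi(\delta,p)\le0$ for all $p\in\Sigma$.

Let $v=\delta+\omega\delta+\cdots+\omega^{j-1}\delta$, and let $\Sigma_v=\{p\;|\;v_p>0\}$. Then $\omega v=v$ and $\chi(p,v)=\chi(v,\omega p)\le0$ for all $p \in \Sigma$.
By Lemma \ref{lem.v}, the additive function $\chi(-,v)$ is $\le0$ on every subquotient of $C$. Since $\chi(C,v)=0$, it is zero on every subquotient of $C$.

Let $S$ be a simple subquotient of $C$ that is not in $\Sigma_v$, and let $p\in\Sigma_v$. Because $\Sigma_v$ is stable under $\omega$, both $\Hom(S,p)$ and $\Ext^2(S,p)$ are zero.
Hence $0=\chi(S,v)=-\sum_pv_p\ext^1(S,p)$, and so
\begin{equation}
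\label{eq.orth}
\Ext^1(S,p)=0\qquad\hbox{for all }p\in\Sigma_v.
\end{equation}

Now let $C=C_0\supset C_1\supset\cdots\supset C_r$ be any chain with simple factors. Suppose $\Hom(C_i,p)=0$ for all $p\in\Sigma_v$, as is the case for $i=0$.
Then $C_i/C_{i+1}\notin\Sigma_v$, so (\ref{eq.orth}) gives $\Hom(C_{i+1},p)=0$ for all $p\in\Sigma_v$. By induction, no finite length quotient of $C$ has a composition factor in $\Sigma_v$.
But each $E_n$ is a subobject of a finite length quotient of $C$, and some $E_n$ has a composition factor in $\Sigma_v$. This is a contradiction.
\end{pf}

\subsection{Proof of Theorem \ref{thm.points}}
Suppose $X$ has few points. By Proposition \ref{prop.length}, $C$ has a composition series. If a factor $S$ is a point, then $\omega^jS\cong S$. If it is a curve, then Theorem \ref{thm.simple}
applied to $S,\omega S,\ldots,\omega^{j-1}S$ gives $P_{\omega^jS}=P_S$. Therefore $P_{\omega^jC}=P_C$.

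Let $D=P_{\omega^j\cO}-P_\cO$. Since $[C]=[\cO]-[\cO(-m)]$, we have shown that $D(x)=D(x-m)$. Hence $D$ is constant, and $X$ has canonical degree zero. \hfill$\square$

\section{The commutative curve}
\label{sect.curve}

\subsection{}
We need one more lemma to pass from points to ideals.

\begin{lem}
\label{lem.PI}
Let $b\ge1$. Suppose there is a set of $A$-modules, all of whose components have dimension $\le b$, such that the intersection of their annihilators is zero. Then $A$ is birationally PI.
\end{lem}
\begin{pf}
For each $c\in\cR$ choose a shift $M^c$ of one of the modules and an element $x_c\in M^c_0$ such that $x_cc\ne0$. By the Ore condition, the sets $cA\cap\cR$ have the finite intersection property,
so they lie in an ultrafilter on $\cR$. Let $K$ be the corresponding ultrapower of $k$, and let $M$ be the graded module whose component $M_n$ is the ultraproduct of the $M^c_n$.
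Then $M$ is a $(K,A)$-bimodule and $\dim_KM_n\le b$.

Let $x\in M_0$ be the class of $(x_c)$. If $c'\in cA\cap\cR$, then $x_{c'}c\ne0$. Hence $xc\ne0$ for all $c\in\cR$, and the $\Fract(A)$-module $M\cR^{-1}$ is non-zero.
By \S\ref{ssect.fract} it is faithful. Finitely many elements of $(M\cR^{-1})_n$ have a common denominator, so $\dim_K(M\cR^{-1})_n\le b$.
Thus $\Fract(A)_0$ embeds in a product of matrix rings over $K$ of size $\le b$, and satisfies the identities of $b\times b$ matrices.
\end{pf}

\subsection{Proof of Theorem \ref{thm.curve}}
By Theorem \ref{thm.points} there is an infinite set $\Omega$ of points with the same Hilbert polynomial, a constant $P$. For $p\in\Omega$ let $M^p=\Gamma(p)_{\ge n}$, where $n$ is chosen so that $p$ is
$n$-regular. The Hilbert function of $M^p$ in degrees $\ge n$ has period $N$ and average $P$, so is bounded by $NP$. Let $\fb$ be the intersection of the annihilators of the $M^p$.
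If $\fb=0$, then $A$ is birationally PI by Lemma \ref{lem.PI}.

Suppose $\fb\ne0$. By \S\ref{ssect.fract}, $\fb$ contains a regular homogeneous element of positive degree, so $B:=\pi(A/\fb)$ has dimension at most 1.
If $M^p_i\ne0$, then $p(i)$ is a quotient of $B$, and for each $p \in \Omega$ this happens for infinitely many $i$. If $B$ had finite length, every $p\in\Omega$ would therefore be periodic and
a shift of one of the finitely many composition factors of $B$. That is impossible because $\Omega$ is infinite. Hence $\dim B=1$ and $\GKdim(A/\fb)=2$.

Finally, $\fb$ contains a product of graded primes $\fp_1,\ldots,\fp_r$, each containing $\fb$. So $A/\fb$ has a finite filtration whose factors are finitely generated modules over the rings $A/\fp_i$.
It follows that $\GKdim(A/\fp_i)=2$ for some $i$. \hfill$\square$

\subsection{Proof of Corollary \ref{cor.CY}}
By \cite[\S5]{RR}, $A$ is Artin-Schelter regular of dimension 3 over $A_0$. In particular it has global dimension 3 and the total Ext groups from $A_0$ to $A$ are finite dimensional.
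The same is then true with any finitely generated module in place of $A$. This is the condition $\chi$, so (S1) holds.

By \cite[\S4]{MM} (see also \cite{MU}), (S2) holds, and $\omega$ is the twist by a graded automorphism followed by the shift $(-\ell)$.
Since $A_0$ is semisimple, the last term in the minimal resolution of $A_0$ is generated in positive degree, so $\ell>0$. Thus
\begin{equation}
\label{eq.ell}
P_{\omega F}(x)=P_F(x-\ell),\qquad\ell>0.
\end{equation}

The indecomposable summands of $\cO$ generate $K_0(\coh X)$ as a module over $\ZZ[z^{\pm1}]$, where $z$ acts as the shift $(-1)$. The minimal resolutions of the simple $A$-modules give a square matrix of
relations among these generators, and that matrix is the identity at $z=0$. Its determinant is a non-zero polynomial that annihilates $K_0(\coh X)$. This proves (S3).

By (\ref{eq.ell}), the canonical degree of $X$ is not zero, so Theorems \ref{thm.points} and \ref{thm.curve} apply. By (\ref{eq.ell}) and Theorem \ref{thm.simple}, $X$ has no simple curves.
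Hence, if $\GKdim(M)=2$, a simple quotient $p$ of $\pi M$ is a point, and the image of $M\to\Gamma(p)$ has GK-dimension 1. \hfill$\square$

\end{document}
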